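\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Ext}{\mathrm{Ext}}

\title{The Approximation Threshold of\\ the Hylland-Zeckhauser Scheme\\ for One-Sided Matching Markets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hylland-Zeckhauser (HZ) scheme is the classic market mechanism for matching $n$ agents to $n$ goods under cardinal utilities. Its equilibria are now known to be intractable, and the Nash bargaining solution has been proposed as a replacement. How much of the utility that the scheme promises an agent can an efficient algorithm deliver to her?

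We answer this question, including the leading constant in the exponent (logarithms are to base 2):
\begin{enumerate}
\item The Nash bargaining solution gives every agent at least a $2^{-(1+o(1))\sqrt{\log n}}$ fraction of her utility in \emph{every} HZ equilibrium.
\item For each $\epsilon>0$, it is PPAD-hard to find an allocation that gives every agent a $2^{-(1-\epsilon)\sqrt{\log n}}$ fraction of her utility in \emph{some} HZ equilibrium.
\end{enumerate}
Thus the scheme has no efficient constant-factor, or even polylogarithmic, approximation unless PPAD is tractable, and Nash bargaining is an asymptotically optimal efficient substitute for it.
\end{abstract}

\section{Introduction}
\label{sec.intro}

Hylland and Zeckhauser \cite{HZ} proposed to match agents to goods by giving each agent one dollar and letting her buy probability shares of the goods at market-clearing prices. The outcome is envy-free, and it is Pareto optimal when agents choose cheapest optimal bundles. Vazirani and Yannakakis \cite{VY} began the study of the complexity of this scheme. They gave an efficient algorithm for bivalued utilities and placed the general problem in FIXP. They also asked for efficient approximation algorithms, leaving the choice of a definition open.

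Since then, computing an equilibrium has been shown to be FIXP-complete \cite{LTY}, and satisfying the equilibrium conditions approximately has been shown to be PPAD-hard \cite{CCPY}. These results say that supporting prices are hard to find. They do not say how much the agents must lose as a consequence. An agent cares only about the lottery she receives, so a market designer would be content with any allocation under which each agent does about as well as at an equilibrium. Hosseini and Vazirani \cite{HV} proposed to replace the scheme by the Nash bargaining solution, which is the optimum of a convex program. For Fisher markets with separable concave utilities, where equilibria are also intractable, this substitution costs each agent a factor of at most 2 \cite{GTV}.

We settle the corresponding question for the HZ scheme. Say that an allocation is a $\gamma$-approximation of an equilibrium if it gives every agent at least $1/\gamma$ of her equilibrium utility. We show that, unless PPAD is tractable, the best factor achievable in polynomial time is
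\[ \gamma \;=\; 2^{(1\pm o(1))\sqrt{\log n}} , \]
and that Nash bargaining achieves it. The algorithm approximates all equilibria at once. The hardness holds even if the algorithm may choose which equilibrium to approximate and outputs no prices. To our knowledge, these are the first super-constant inapproximability result for the scheme and the first matching upper and lower bounds for any notion of approximating it.

\subsection{Where the threshold comes from}
\label{sec.ideas}

At equilibrium, an agent's choices are described by a line in the price-utility plane. No good lies above her line, the goods she buys lie on it, and its height at price 1 is her utility. Suppose an agent does $K$ times better at equilibrium than under Nash bargaining. Then one of her goods has about $K$ other claimants, and they must do well enough at equilibrium to stay away from it. We show that the Euclidean norm of the coefficients of the line drops by a factor of at most about $\sqrt2$ in passing from the agent to these claimants. Repeating the argument, the market has about $K\cdot(K/\sqrt2)\cdot(K/2)\cdots\approx 2^{\log^2K}$ agents. This gives the upper bound (Section \ref{sec.nash}).

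For the lower bound it does not suffice to exhibit one such cascade, since an algorithm could simply favor the agent at its top. We build a symmetric market, the \emph{grid}, in which \emph{any} agent can be put at the top of a cascade by making certain goods expensive, while no allocation serves more than a small fraction of the agents well (Section \ref{sec.grid}). A circuit inside the market solves a PPAD-complete problem, and a hash of the solution selects the agent at the top (Section \ref{sec.gates}). A good approximation must therefore place the hash in a short list. From many such lists we recover the solution (Section \ref{sec.hard}).

\subsection{Related work}
\label{sec.related}

Earlier work on approximating the scheme measures the additive violation of the equilibrium conditions, at prices that the algorithm outputs. Chen, Chen, Peng and Yannakakis \cite{CCPY} proved PPAD-hardness for inverse-polynomial error with four utility values, and Panageas, Shein, Taherijam and Vazirani \cite{PSTV} did so with three. Braverman, Liu, Xue and Zhou \cite{BLXZ} obtained hardness for a small constant error under the PCP-for-PPAD conjecture, a proof of which appears in \cite{OAI}; we do not use it. Liu, Tao and Yan \cite{LTY} achieve error $0.0756$ in polynomial time. None of these bounds compares an agent's utility with her utility at an actual equilibrium.

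That comparison is the measure used by Cole, Gkatzelis and Goel \cite{CGG} and by Garg, Tao and V\'egh \cite{GTV}. The latter prove the factor 2 mentioned above for a class they call Gale-substitutes. For matching markets, Tr\"obst and Vazirani \cite{TV} showed that Nash bargaining is envy-free and incentive compatible within a factor of 2.

The closest work in technique is that of Abebe, Cole, Gkatzelis and Hartline \cite{ACGH}. They ask how far an agent's Nash bargaining utility can fall when other agents leave, and bound the worst case between $\Omega(2^{\sqrt{\log n}/2})$ and $O(2^{2\sqrt{\log n}})$. The idea of a cascade whose levels multiply in size is theirs. We apply it to a different comparison, find the exact rate, and turn it into computational hardness.

Our gates use the effect exploited in \cite{CCPY}: the price of a cheap good determines how much money its buyers have left. We reduce from Pure-Circuit \cite{DFHM}. Lemma \ref{lem.wronskian} is the Wronskian argument of Guruswami and Kopparty \cite{GK}. Recovering a witness from lists of candidates for its encoding goes back at least to Sivakumar \cite{Siv}.

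\section{The Hylland-Zeckhauser Scheme and Its Approximation}
\label{sec.model}

There are $n$ agents and $n$ goods, and agent $i$ has utility $u_{ij}\ge0$ for good $j$. We assume that every agent has positive utility for some good; a row of zeros can be replaced by a row of ones without changing the equilibria. A \emph{bundle} is a probability vector over the goods. An \emph{allocation} is a doubly stochastic matrix $x$, whose row $x_i$ is the bundle of agent $i$. She \emph{buys} good $j$ if $x_{ij}>0$, and her utility is $u_i\cdot x_i$.

\begin{definition}[\cite{HZ}]
An allocation $x$ and prices $p\ge0$ form an \emph{equilibrium} if, for each agent $i$, the bundle $x_i$ costs at most 1 and maximizes her utility among the bundles that cost at most 1.
\end{definition}

An equilibrium always exists \cite{HZ}. Some authors also require each bundle to be a cheapest optimal one. Both of our theorems remain true under that convention, since it only shrinks the set of equilibria.

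\begin{definition}
An allocation $y$ is a \emph{$\gamma$-approximation} of the equilibrium $(x,p)$ if $u_i\cdot y_i\ge (u_i\cdot x_i)/\gamma$ for every agent $i$. A \emph{Nash bargaining solution} is an allocation $y$ that maximizes $\sum_i\ln(u_i\cdot y_i)$.
\end{definition}

\begin{theorem}
\label{thm.upper}
Let $y$ be a Nash bargaining solution and $(x,p)$ an equilibrium. For $k\ge2$, the number of agents with $u_i\cdot x_i\ge 2^k\,(u_i\cdot y_i)$ is at most
\[ n\cdot2^{-k^2+O(k\log k)} . \]
Hence $y$ is a $2^{\sqrt{\log n}+O(\log\log n)}$-approximation of every equilibrium. For rational utilities, a rational allocation with this approximation guarantee can be computed in polynomial time.
\end{theorem}

\begin{theorem}
\label{thm.lower}
Fix $0<\epsilon<1$. Given rational utilities, it is PPAD-hard to find an allocation that is a $2^{(1-\epsilon)\sqrt{\log n}}$-approximation of at least one equilibrium.
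\end{theorem}

\begin{remark}
Equilibria are unchanged when a constant is added to an agent's utilities, but the approximation factor is not. The most demanding convention gives each agent's worst good utility 0. Theorem \ref{thm.upper} applies to it, and the instances in Theorem \ref{thm.lower} satisfy it.
\end{remark}

\section{Properties of Equilibria}
\label{sec.properties}

The following consequences of LP duality are standard; see \cite{VY}.

\begin{lemma}
\label{lem.line}
Every equilibrium allocation $x$ is supported by equilibrium prices $p$ with $\min_jp_j=0$. At these prices, each agent $i$ has a \emph{line} $\ell_i(z)=\mu_i+\alpha_iz$, with $\mu_i,\alpha_i\ge0$, such that:
\begin{enumerate}
\item $u_{ij}\le\ell_i(p_j)$ for every good $j$, with equality if she buys $j$.
\item If $\alpha_i>0$, she spends exactly 1.
\item Her utility is $\ell_i(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
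Let $p_0$ be the minimum price. The prices sum to at most $n$, so if $p_0\ge1$ then all prices are 1. Every bundle is then affordable, as it is when all prices are 0. If $p_0<1$, replacing $p_j$ by $(p_j-p_0)/(1-p_0)$ leaves the set of affordable bundles unchanged.

Let $\mu_i$ and $\alpha_i\ge0$ be optimal dual variables for the size and cost constraints of agent $i$. The three statements are dual feasibility, complementary slackness and strong duality. Applying the first to a good of price 0 gives $\mu_i\ge0$.
\end{proof}

From now on the minimum price is 0. The next example shows the source of the loss in each round of the cascade.

\begin{example}
\label{ex.mix}
Let $t$ be large. Good $j$ has price 0 and utility 1, and good $k$ has price $t$ and utility $t$. An agent who values both mixes them and gets utility almost 2. Now consider an agent who values only \emph{one} of them, and who also has a good of price 1 and utility slightly above 1. She buys just the latter. If she values $j$, a flat line supports this choice, and if she values $k$, a steep line does. So the rivals of the first agent can be kept away with about half her utility.
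\end{example}

\section{The Guarantee of Nash Bargaining}
\label{sec.nash}

Fix an equilibrium $(x,p)$ and a Nash bargaining solution $y$. Scale each agent's utilities so that $u_i\cdot y_i=1$. Since utilities are nonnegative, $y$ remains optimal if row and column sums are only required to be at most 1. By the KKT conditions, there are $P_j\ge0$ and $Q_i\ge0$ with
\begin{equation}
\label{eq.kkt}
u_{ij}\le P_j+Q_i,\qquad\text{with equality if }y_{ij}>0 .
\end{equation}
Multiplying by $y_{ij}$ and summing over $j$ gives $\sum_jP_jy_{ij}+Q_i=1$. Hence
\begin{equation}
\label{eq.spend}
Q_i\le1\qquad\text{and}\qquad\sum_jP_jy_{ij}\le1 .
\end{equation}

\textbf{Notation:} Let $\nu_i$ be the Euclidean length of the vector $(\mu_i,\alpha_i)$, and let $h_j$ be that of $(1,p_j)$. The inner product of these two vectors is $\ell_i(p_j)$, so $u_{ij}\le\nu_ih_j$. For $K>0$, let
\[ A_K=\{i:\nu_i\ge K\}\qquad\text{and}\qquad G_K=\{j:P_j\ge Kh_j\} . \]

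\begin{lemma}
\label{lem.count}
$|A_K|\ge K\sum_{j\in G_K}h_j$.
\end{lemma}

\begin{proof}
If $j\in G_K$ and $y_{ij}>0$, then $\nu_ih_j\ge u_{ij}\ge P_j\ge Kh_j$ by \eqref{eq.kkt}, so $i\in A_K$. By \eqref{eq.spend},
\[ K\sum_{j\in G_K}h_j\ \le\ \sum_{j\in G_K}P_j\ =\ \sum_{i\in A_K}\sum_{j\in G_K}P_jy_{ij}\ \le\ |A_K| . \qedhere \]
\end{proof}

\begin{lemma}
\label{lem.angle}
Let $0<\delta\le1/8$. Each agent $i$ buys, in $x$, a set $J_i$ of goods such that
\[ \sum_{j\in J_i}x_{ij}h_j\ge\frac\delta2\qquad\text{and}\qquad u_{ij}\ge\frac{1-2\delta}{\sqrt2}\,\nu_ih_j\quad\text{for all }j\in J_i . \]
\end{lemma}

\begin{proof}
We measure the angle of a vector from the first axis.

\textbf{Case 1:} $\mu_i\ge\alpha_i$. Let $J_i$ consist of the goods she buys at price at most $1+\delta$. Her bundle costs at most 1, so $\sum_{j\in J_i}x_{ij}\ge\delta/(1+\delta)\ge\delta/2$, and $h_j\ge1$. The vector $(\mu_i,\alpha_i)$ has angle in $[0,\pi/4]$. For $j\in J_i$, the vector $(1,p_j)$ has angle in $[0,\pi/4+\delta]$.

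\textbf{Case 2:} $\alpha_i>\mu_i$. Then she spends exactly 1. Let $J_i$ consist of the goods she buys at price at least $1-\delta$. She spends at most $1-\delta$ on the others, so $\sum_{j\in J_i}x_{ij}p_j\ge\delta$, and $h_j\ge p_j$. The two angles now lie in $[\pi/4,\pi/2]$ and $[\pi/4-\delta,\pi/2]$.

In both cases the two vectors are within angle $\pi/4+\delta$ of each other. Their inner product is $u_{ij}$, since she buys $j$. Finally, $\cos(\pi/4+\delta)=(\cos\delta-\sin\delta)/\sqrt2\ge(1-2\delta)/\sqrt2$.
\end{proof}

\begin{lemma}
\label{lem.grow}
Let $0<\delta\le1/8$, $\lambda=(1-4\delta)/\sqrt2$ and $K\ge1/\delta$. Then $|A_{\lambda K}|\ge\frac{\delta}{2}\,\lambda K\,|A_K|$.
\end{lemma}

\begin{proof}
Let $i\in A_K$ and $j\in J_i$. By \eqref{eq.kkt}, \eqref{eq.spend} and $h_j\ge1$,
\[ P_j\ \ge\ u_{ij}-1\ \ge\ \Big(\frac{1-2\delta}{\sqrt2}K-1\Big)h_j\ \ge\ \lambda Kh_j . \]
So $J_i\subseteq G_{\lambda K}$. Each good has unit supply, and therefore
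\[ \sum_{j\in G_{\lambda K}}h_j\ \ge\ \sum_{i\in A_K}\sum_{j\in J_i}x_{ij}h_j\ \ge\ \frac\delta2|A_K| . \]
Now apply Lemma \ref{lem.count} with $\lambda K$ in place of $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.upper}]
Agent $i$ has equilibrium utility $\mu_i+\alpha_i\le\sqrt2\,\nu_i$. So it suffices to prove $|A_{2^k}|\le n\,2^{-k^2+O(k\log k)}$ for large $k$.

Take $\delta=1/k$ and $K_s=\lambda^s2^k$. For $k\ge8$ and $s\le2k$ we have $(1-4/k)^s\ge2^{-16}$, and so $K_s\ge2^{k-s/2-16}$. Hence $K_s\ge k$ for all $s\le S=\lfloor2(k-16-\log k)\rfloor$. Applying Lemma \ref{lem.grow} $S$ times,
\[ n\ \ge\ |A_{K_S}|\ \ge\ |A_{2^k}|\prod_{s=1}^S\frac{K_s}{2k} . \]
The logarithm of the product is at least
\[ \sum_{s=1}^S\Big(k-\frac s2-17-\log k\Big)\ =\ k^2-O(k\log k) . \]
This proves the first claim. The bound is less than 1 for some $k=\sqrt{\log n}+O(\log\log n)$, which proves the second.

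For the last claim, first-order optimality of $y$ gives $\sum_iu_i\cdot z_i\le n$ for every allocation $z$. In particular, each agent gets at least $1/n$ of her largest utility in $y$. The ellipsoid method \cite{GLS} therefore finds, in polynomial time, a rational allocation $z$ whose objective value is within $1/10$ of the optimum. With $r_i=u_i\cdot z_i$, we get $\sum_i(r_i-1-\ln r_i)\le1/10$. Every term is nonnegative, so every $r_i$ exceeds $1/2$.
\end{proof}

\section{Gates}
\label{sec.gates}

In the rest of the paper a good may have several \emph{copies}, meaning goods that every agent values equally. The number $n$ counts copies. An agent \emph{values} a good if her utility for it is positive, and utilities that we do not mention are 0.

\subsection{Anchors and readers}

An \emph{anchor} of a good is an agent who has utility 1 for it and values nothing else. A good is \emph{anchored} if it has more anchors than copies. Our markets will have the following property:
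\begin{equation}
\label{eq.anchored}
\text{for each agent, all her goods of maximum utility are anchored.}
\end{equation}

\begin{lemma}
\label{lem.basic}
In every equilibrium of a market satisfying \eqref{eq.anchored}:
\begin{enumerate}
\item Every copy of an anchored good has price more than 1.
\item Every agent has $\alpha_i>0$ and spends exactly 1. All copies of a good have the same price.
\item If agent $i$ buys a good that she does not value, then its price is 0 and $\mu_i=0$.
\item If all the goods that agent $i$ values have price more than 1, then $\mu_i=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) Otherwise each anchor can afford her maximum utility. She then takes a full unit of the good, and demand exceeds supply.

2) If $\alpha_i=0$, then $i$ buys only goods of maximum utility. By part 1 she cannot afford this. Since $\alpha_i>0$, she buys only cheapest copies of a good, and every copy is bought by someone.

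3) For such a good $j$ we have $\mu_i+\alpha_ip_j=0$.

4) She must buy some good of price at most 1, and part 3 applies.
\end{proof}

We will use part 3 repeatedly: \emph{a good of positive price is sold entirely to agents who value it.}

Each \emph{wire} $v$ of a circuit is represented by a \emph{signal good} $S_v$, with one copy and four anchors. These anchors spend all their money on it, so $p(S_v)\ge4$. A \emph{reader of $v$ on good $g$, with coefficient $0<\kappa<1$,} is an agent with utility 1 for $S_v$ and $\kappa$ for $g$. Her \emph{reserve} is $\kappa\,p(S_v)$.

\begin{lemma}
\label{lem.reader}
If $p(g)$ is above her reserve, a reader does not buy $g$. If $p(g)$ is below her reserve, she buys at least $\min\{3/4,\,1/p(g)\}$ units of $g$; if moreover $p(g)\le1$, she buys only $g$ and $S_v$.
\end{lemma}

\begin{proof}
Her line satisfies $\ell(0)\ge0$ and $\ell(p(S_v))\ge1$, so $\ell(z)\ge\min\{1,z/p(S_v)\}$ for $z\ge0$. This gives the first claim.

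Let $p(g)$ be below her reserve, and suppose she buys a good that she does not value. Then $\mu=0$, and $\kappa\le\alpha\,p(g)$ gives $\alpha\,p(S_v)>1$. So she does not buy $S_v$, and she spends her dollar on $1/p(g)$ units of $g$. This is less than her whole bundle, so $p(g)>1$. In the remaining case she buys only $g$ and $S_v$, and she can afford at most $1/4$ unit of $S_v$.
\end{proof}

\subsection{The NOR gate}

Fix an integer $\rho>2$. Each wire $w$ is the output of exactly one \emph{gate}. The gate has one or two input wires and an integer \emph{threshold} $\theta$ with $2\le\theta<\rho$. Cycles are allowed. The gate consists of the following, where $N_w=\rho^2\Lambda_w$:
\begin{itemize}
\item A good $R_w$ with $N_w+1$ copies.
\item $N_w$ \emph{holders}, who are readers of $w$ on $R_w$ with coefficient $1/2$.
\item For each input $v$, three readers of $v$ on $R_w$ with coefficient $1/(\theta\Lambda_v)$.
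\end{itemize}
Here $\Lambda_w$ is the number of agents in the whole market who value $S_w$, not counting the holders of $w$. Thus $\Lambda_w\ge4$. It depends only on the wiring, so the definition is not circular.

The \emph{strength} of wire $w$ is $\sigma_w=p(S_w)/\Lambda_w$. The wire is \emph{low} if $\sigma_w\le1$, \emph{high} if $\sigma_w\ge\rho$, and \emph{pure} if it is low or high.

\begin{lemma}
\label{lem.gate}
If some input $v$ has $\sigma_v>\theta$, then $w$ is low. If every input $v$ has $\sigma_v\le\theta-1$, then $w$ is high.
\end{lemma}

\begin{proof}
The readers of input $v$ have reserve $\sigma_v/\theta$, and the holders have reserve at least 2.

Suppose $\sigma_v>\theta$. If $p(R_w)\le1$, then the holders buy only $R_w$ and the single copy of $S_w$, so they take at least $N_w-1$ units of $R_w$. The three readers of $v$ take at least $9/4$ more, which exceeds the supply. Hence $p(R_w)>1$, and every holder has $\mu=0$. At most $N_w+6$ agents value $R_w$, so $p(R_w)\le2$. If a holder buys $S_w$, then $1/2\le p(R_w)/p(S_w)$, and so $p(S_w)\le4\le\Lambda_w$. If no holder does, then $S_w$ is paid for by at most $\Lambda_w$ agents. In both cases $w$ is low.

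Now suppose every input has strength at most $\theta-1$. Its readers then have reserve at most $1-1/\rho$. At any higher price only the holders would buy $R_w$, and they cannot take $N_w+1$ units. So $p(R_w)\le1-1/\rho$. Each holder therefore spends at least $1/\rho$ on $S_w$, and $p(S_w)\ge N_w/\rho=\rho\Lambda_w$.
\end{proof}

Read low as 0 and high as 1. On pure inputs, a gate computes NOR, or NOT if it has one input. So any Boolean circuit can be simulated by gates of threshold 2, and the simulation is correct whenever its input wires are pure. A one-input gate also acts as a comparator: its output is pure unless the strength of its input lies in $(\theta-1,\theta]$.

\section{The Grid}
\label{sec.grid}

Fix an integer $t\ge5$ and a prime $q$ with $2t^2<q\le4t^2$. Put
\[ H=t^22^t,\qquad b_d=2^{-d}(1+2/t)^{2d},\qquad f_d=(1+2/t)\,b_d\qquad(0\le d\le t). \]
Then $b_d$ is decreasing in $d$, and $2^{-d}\le b_d\le e^42^{-d}$. We assume $\rho>tH$.

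\subsection{Agents and goods}

Let $T$ be the space of polynomials over $\F_q$ of degree less than $2t$. For $0\le d<t$, let $Y_d$ and $Z_d$ be two copies of the space of polynomials of degree less than $\lceil(t-d)/\log q\rceil$. Thus $2^{t-d}\le|Y_d|=|Z_d|\le q\,2^{t-d}$. There is one \emph{grid agent} for each point of
\[ \Omega=Y_0\oplus Z_0\oplus\cdots\oplus Y_{t-1}\oplus Z_{t-1}\oplus T . \]
Since $2\sum_{d<t}(t-d)=t^2+t$, we have
\begin{equation}
\label{eq.size}
t^2\ \le\ \log|\Omega|\ \le\ t^2+O(t\log t) .
\end{equation}
For $c\in\F_q$ and $y\in Y_d$, let $\phi_c(y)=(X-c)^t\,y(X)\in T$. Let $Y_{d,c}$ be the subspace of $\Omega$ consisting of the points with some $y$ in the component $Y_d$, $\phi_c(y)$ in the component $T$, and 0 elsewhere.

Each \emph{grid good} has $t$ copies and a set of \emph{members} in $\Omega$, who all have the same utility for it. For each \emph{level} $0\le d<t$ there are goods of Types A to D, and in addition there are goods of Type E:

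\begin{center}
\begin{tabular}{c|l|c|c}
Type & one good for each & utility of members & anchors\\ \hline
A & coset of $Y_d$ & $b_d$ & 0\\
B & $c\in\F_q$ and coset of $Y_{d,c}$ & $t\,b_d$ & $t+1$\\
C & coset of $Z_d$ & $f_d$ & 0\\
D & coset of $Z_d$ & $f_d$ & $t+1$\\
E & single point of $\Omega$ & $2b_t$ & 0
\end{tabular}
\end{center}

The largest utility of a grid agent is $t$. It is attained only on Type B goods of level 0, so \eqref{eq.anchored} holds for these agents.

Each grid good $g$ also has its own \emph{control wire} $v$, and $tH+1$ readers of $v$ on $g$ with coefficient $1/(t\Lambda_v)$. Their reserve is $\sigma_v/t$.

\begin{lemma}
\label{lem.control}
If the control wire of $g$ is high, then $p(g)>H$. If it is low, then the readers on $g$ do not buy $g$ at any price above $1/t$.
\end{lemma}

\begin{proof}
If the wire is high, the reserve exceeds $H$. At a price of at most $H$, each reader would buy at least $1/H$ units by Lemma \ref{lem.reader}, for a total of more than $t$. If the wire is low, the reserve is at most $1/t$.
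\end{proof}

The goods are too scarce to serve many grid agents at once.

\begin{lemma}
\label{lem.scarce}
In every allocation, the total utility of the grid agents is $O(t^5)\,2^{-t}|\Omega|$.
\end{lemma}

\begin{proof}
Level $d$ has at most $(q+3)\,2^{d-t}|\Omega|$ goods. Each has $t$ copies, and each copy is worth at most $t\,b_d\le e^4t\,2^{-d}$. So each of the $t$ levels contributes $O(t^4)\,2^{-t}|\Omega|$. The Type E goods contribute at most $2b_t|\Omega|$.
\end{proof}

\subsection{The tree of a center}

For each \emph{center} $a\in\Omega$ we now define a tree of agents rooted at $a$. It will fill $\Omega$ up to a factor of $2^{O(t\log t)}$, which is what the constant in the exponent requires. Its branches are kept apart by the small component $T$, using the next lemma.

\begin{lemma}
\label{lem.wronskian}
Let $W\subseteq T$ be a subspace of dimension $d\le t$. There is a $c\in\F_q$ such that no nonzero element of $W$ is divisible by $(X-c)^t$.
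\end{lemma}

\begin{proof}
Assume $d\ge1$. Take a basis $w_1,\dots,w_d$ of monic polynomials with distinct degrees, and consider the Wronskian $\det\big(w_i^{(j)}\big)$, where $1\le i\le d$ and $0\le j<d$. Its leading coefficient is the Vandermonde determinant of the degrees, which is nonzero because $q>2t$. Its degree is less than $2t^2<q$. So it is nonzero at some $c\in\F_q$. Then no nonzero element of $W$ vanishes at $c$ together with its first $d-1$ derivatives.
\end{proof}

Let $y_0\in Y_0,\ y_1\in Y_1,\dots$ be nonzero. Define $c_0,\psi_0,c_1,\psi_1,\dots$ in turn: $c_d$ is the least element given by Lemma \ref{lem.wronskian} for the span of $\psi_0,\dots,\psi_{d-1}$, and $\psi_d=\phi_{c_d}(y_d)$. Then $c_d$ depends only on $y_0,\dots,y_{d-1}$. Each $\psi_d$ is a nonzero multiple of $(X-c_d)^t$, so the $\psi_d$ are linearly independent.

The nodes of the tree are \emph{mixers}, \emph{flat agents} and \emph{steep agents}. The root $a$ is a mixer of level 0.
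\begin{enumerate}
\item Let $i$ be a mixer of level $d<t$. Let $y_0,\dots,y_{d-1}$ be the components of $i-a$ in $Y_0,\dots,Y_{d-1}$; by construction they are nonzero. She \emph{owns} the Type A good $i+Y_d$ and the Type B good $i+Y_{d,c_d}$. The other members of the first are her flat children. The other members of the second are her steep children. These children have level $d$.
\item A flat agent $i$ of level $d$ owns the Type C good $i+Z_d$. A steep agent $i$ of level $d$ owns the Type D good $i+Z_d$. The other members of this good are her children, and they are mixers of level $d+1$.
\item A mixer of level $t$ owns her Type E good.
\end{enumerate}
A grid good is \emph{open for $a$} if it has an owner, and \emph{closed for $a$} otherwise.

\begin{lemma}
\label{lem.tree}
The following hold:
\begin{enumerate}
\item No agent occurs twice in the tree. Hence the only open goods valued by a node are those she owns and the one through which she is a child.
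\item For each grid good, a Boolean circuit of size $t^{O(1)}$, constructible in time $t^{O(1)}$, decides from $a$ whether the good is open.
\end{enumerate}
\end{lemma}

\begin{proof}
1) Let $i$ be a node at depth $m$, and write $i-a=(y_0,z_0,y_1,z_1,\dots;\tau)$. Among the $y$ and $z$ components, exactly the first $m$ are nonzero. Also $\tau=\sum_{d\in S}\psi_d$, where $S$ is the set of levels at which the path from the root enters a steep child. So the point $i$ determines $m$, the $y_d$ and the $z_d$, and hence the $\psi_d$. By linear independence it also determines $S$, and therefore the entire path. The second claim follows because the members of an open good are its owner and its children.

2) For a good of Type A or B at level $d$, the only possible owner is the unique member $i$ such that $i-a$ has zero component in $Y_d$. For Types C and D the same holds with $Z_d$, and for Type E there is only one member. By the description in part 1, we can test whether $i$ is a node of the required kind, and compute $c_d$, by linear algebra over $\F_q$ and by trying all $q$ values for each $c_e$.
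\end{proof}

\subsection{The utility of the center}

Say that the grid is \emph{tuned to $a$} in an equilibrium if the control wire of each grid good is low when the good is open for $a$, and high when it is closed for $a$.

\begin{lemma}
\label{lem.center}
In any equilibrium in which the grid is tuned to $a$, agent $a$ has utility at least 1.
\end{lemma}

\begin{proof}
We prove, by downward induction on $d$, that every mixer of level $d$ has
\begin{equation}
\label{eq.mixer}
\ell(1)\ \ge\ \frac{2t}{t+1}\,b_d .
\end{equation}
The case $d=0$ gives the lemma. By Lemma \ref{lem.control}, closed goods have price more than $H$. An open good of price more than $1/t$ is sold only to its members and its anchors.

A mixer of level $t$ is the only member of her Type E good, and she cannot take $t$ units of it. So its price is at most $1/t$, and $\ell(1)\ge2b_t$.

Now let $d<t$, and assume \eqref{eq.mixer} for level $d+1$.

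\textbf{Step 1: open goods of Types C and D at level $d$.} The children of such a good are mixers of level $d+1$, and they have
\[ \ell(1)\ \ge\ \frac{2t}{t+1}\,b_{d+1}\ =\ \frac{t+2}{t+1}\,f_d\ >\ f_d . \]
So they do not buy it at a price of 1 or more. A Type C good of price more than 1 could then be sold only to its owner, which is impossible. A Type D good of price more than $1+2/t$ could be sold only to its owner and its $t+1$ anchors, who cannot pay for $t$ copies. Hence open Type C goods have price at most 1, and open Type D goods have price at most $1+2/t$.

\textbf{Step 2: open goods of Type A at level $d$.} Let $g$ be such a good, and suppose one of its flat children buys it. Her own Type C good gives $\ell(1)\ge f_d>b_d=\ell(p(g))$, so $p(g)<1$. She spends exactly 1, so she also buys a good of price more than 1, and she must value that good. It is neither $g$ nor her Type C good, so by Lemma \ref{lem.tree} it is closed. Its price exceeds $H$ and its utility is at most $t$, so $\alpha\le t/H=2^{-t}/t$. But then
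\[ \frac{2b_d}{t}\ =\ f_d-b_d\ \le\ \ell(1)-\ell(p(g))\ \le\ \alpha\ \le\ \frac{2^{-t}}{t}, \]
which is false. So the owner is the only member who can buy $g$. She cannot take $t$ units, and hence $p(g)\le1/t$.

\textbf{Step 3: open goods of Type B at level $d$.} Let $g$ be such a good, and suppose $p(g)>t$. By Lemma \ref{lem.tree}, a steep child of $g$ values only $g$, her own Type D good, and closed goods. All of these have price more than 1, the Type D good because it is anchored. So she has $\mu=0$ by Lemma \ref{lem.basic}. Step 1 then gives $\alpha\ge f_d/(1+2/t)=b_d$. Thus $\ell(p(g))>t\,b_d$, and she does not buy $g$. The owner and the anchors have only $t+2<t^2$ dollars, a contradiction. Hence $p(g)\le t$.

\textbf{Step 4: mixers of level $d$.} By Steps 2 and 3, such a mixer has $\ell(1/t)\ge b_d$ and $\ell(t)\ge t\,b_d$. Therefore
\[ \ell(1)\ =\ \frac{t}{t+1}\,\ell(1/t)+\frac1{t+1}\,\ell(t)\ \ge\ \frac{2t}{t+1}\,b_d . \qedhere \]
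\end{proof}

\section{PPAD-Hardness}
\label{sec.hard}

We use two published results. An instance of \emph{Pure-Circuit} has $N$ variables, each of which is the output of exactly one gate. A solution gives each variable a value in $\{0,1,\bot\}$ so that all gates are satisfied. There are two kinds of gates:
\begin{itemize}
\item NOR has two inputs and one output. If both inputs are 0, the output is 1. If some input is 1, the output is 0.
\item PURIFY has one input and two outputs. At least one output is in $\{0,1\}$. If the input is in $\{0,1\}$, both outputs equal it.
\end{itemize}

\begin{theorem}[Deligkas, Fearnley, Hollender and Melissourgos \cite{DFHM}]
Pure-Circuit is PPAD-complete.
\end{theorem}

The second result is the existence of explicit strong extractors with logarithmic seed length.

\begin{theorem}[Guruswami, Umans and Vadhan \cite{GUV}; see also \cite{RSW}]
\label{thm.ext}
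There is a constant $c^*$ such that, whenever $c^*\log L\le M\le L/4$, there is a polynomial-time computable function $\Ext:\{0,1\}^L\times\{0,1\}^D\to\{0,1\}^M$, with $D\le c^*\log L$, having the following property. If $\xi$ has min-entropy at least $4M$, and $r$ is uniform and independent of $\xi$, then $(r,\Ext(\xi,r))$ is within total variation distance $1/4$ of uniform.
\end{theorem}

\subsection{The market}

Take a Pure-Circuit instance with $N$ variables. We may assume that $N$ is large. Let $C$ be a constant, to be chosen in terms of $\epsilon$, and put
\[ t=\lceil C\sqrt{\log N}\,\rceil,\qquad L=2N,\qquad M=\lfloor\log|\Omega|\rfloor,\qquad m=N+3,\qquad\rho=2N+6+tH . \]
By \eqref{eq.size}, Theorem \ref{thm.ext} applies when $C$ is large enough. We identify $\{0,1\}^M$ with a subset of $\Omega$ by writing numbers in base $q$. The market has three parts.

\textbf{The circuit.} There is a wire for each variable. A NOR gate becomes a gate of threshold $m$. For a PURIFY gate with input $v$, we apply two one-input gates to $v$, of thresholds $m$ and $m+1$. We negate each result by a gate of threshold 2, and these give the two outputs.

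\textbf{The samples.} For each $k\in\{1,\dots,N+1\}$ and each variable $v$, we apply two one-input gates to $v$. The \emph{lower} one has threshold $m-k$, and the \emph{upper} one has threshold $m+1+k$. These thresholds lie between 2 and $2N+5<\rho$. The $L$ output wires with index $k$, in a fixed order, form \emph{sample} $k$.

\textbf{The grids.} For each sample $k$, each $i\in\{1,\dots,L\}$ and each seed $r\in\{0,1\}^D$, there is a separate grid, indexed $(k,i,r)$. A Boolean circuit takes the first $i$ bits of sample $k$, pads them with zeros to length $L$, and applies $\Ext(\cdot,r)$ to obtain a center $a$. For each good of this grid, a circuit from Lemma \ref{lem.tree} makes the control wire low if the good is open for $a$, and high otherwise.

So far there are more agents than copies of goods. Indeed, each signal good has more anchors than copies, and each other good has more readers on it than copies. We add goods that nobody values until the two numbers are equal. Every agent is an anchor, a reader or a grid agent, so \eqref{eq.anchored} holds.

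\begin{lemma}
\label{lem.size}
The market can be constructed in polynomial time. Moreover, $n\le N^{c'}\,2^{t^2+O(t\log t)}$ for a constant $c'$ that does not depend on $C$.
\end{lemma}

\begin{proof}
There are $(N+1)L2^D=N^{O(1)}$ grids. Each has $|\Omega|\,t^{O(1)}$ goods and uses $N^{O(1)}+|\Omega|\,t^{O(1)}$ gates. Each grid good has $2^{O(t)}$ readers and anchors. So the agents other than holders number at most $N^{O(1)}2^{O(t)}|\Omega|$. Each of them values at most one signal good, so this also bounds $\sum_w\Lambda_w$. The number of holders is $\rho^2\sum_w\Lambda_w$, and $\rho=O(N)+2^{O(t)}$. None of these implied constants depends on $C$. The bound now follows from \eqref{eq.size}. It is polynomial in $N$ because $t^2=O(\log N)$, and all utilities are rationals of polynomial length.
\end{proof}

\subsection{Recovering a solution}

A string $\xi\in\{0,1\}^L$, read as a sample, \emph{declares} a value for each variable. The value is 0 if the lower bit of the variable is 1. Otherwise, it is 1 if the upper bit is 0, and $\bot$ if the upper bit is 1.

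\begin{lemma}
\label{lem.sample}
In every equilibrium, some sample has all its wires pure, and its string declares a solution of the Pure-Circuit instance.
\end{lemma}

\begin{proof}
The strength of a variable lies in at most one interval $(\theta-1,\theta]$ with $\theta$ an integer. So each variable makes at most one sample impure, and one of the $N+1$ samples is pure. Let $k$ be its index.

If the lower bit of $v$ is 1, then Lemma \ref{lem.gate} gives $\sigma_v\le m-k\le m-1$. If the upper bit is 0, it gives $\sigma_v>m+k\ge m+1$. Conversely, if wire $v$ is low then its lower bit is 1, because $m-k-1\ge1$. If wire $v$ is high, then both bits are 0. We have shown:
\begin{enumerate}
\item A variable declared 0 has strength at most $m-1$, and a variable declared 1 has strength more than $m+1$.
\item A low variable is declared 0, and a high variable is declared 1.
\end{enumerate}
Together with Lemma \ref{lem.gate}, these show that every NOR gate is satisfied. They also show that both outputs of a PURIFY gate agree with its input whenever the input is declared 0 or 1. Finally, the strength of that input cannot lie in both $(m-1,m]$ and $(m,m+1]$. So at least one output wire is pure, and it is declared 0 or 1.
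\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.lower}]
We have $\log N\le t^2/C^2$. By Lemma \ref{lem.size}, we can therefore fix $C$ so that $\sqrt{\log n}\le(1+\epsilon/2)t$ for large $N$. Then
\[ \gamma\ =\ 2^{(1-\epsilon)\sqrt{\log n}}\ \le\ 2^{(1-\epsilon/2)t} . \]
Let $y$ be a $\gamma$-approximation of some equilibrium. We find a solution of the Pure-Circuit instance from $y$ alone.

Let $U_{k,i,r}$ be the set of those $a\in\{0,1\}^M$ such that agent $a$ of grid $(k,i,r)$ has utility at least $1/\gamma$ in $y$. By Lemma \ref{lem.scarce}, for large $N$,
\begin{equation}
\label{eq.list}
|U_{k,i,r}|\ \le\ \gamma\cdot O(t^5)\,2^{-t}|\Omega|\ \le\ |\Omega|/4\ \le\ 2^M/2 .
\end{equation}
For each $k$ we compute sets of strings $\Xi_{k,0},\dots,\Xi_{k,L}$. The set $\Xi_{k,0}$ contains only the empty string. The set $\Xi_{k,i}$ consists of the one-bit extensions $\xi$ of strings in $\Xi_{k,i-1}$ such that
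\[ \Ext(\xi0^{L-i},r)\in U_{k,i,r}\qquad\text{for every seed }r . \]

We claim that $|\Xi_{k,i}|<2^{4M}$. Otherwise a uniformly random element of $\Xi_{k,i}$, padded with zeros, has min-entropy at least $4M$. Its pair $(r,\Ext(\cdot,r))$ always lies in the set $\{(r,a):a\in U_{k,i,r}\}$. By \eqref{eq.list}, a uniform pair lies in this set with probability at most $1/2$. This contradicts Theorem \ref{thm.ext}. Since $2^{4M}\le|\Omega|^4$ is polynomial in $N$, all the sets can be computed in polynomial time.

Now consider the equilibrium that $y$ approximates. Let $k$ be the sample given by Lemma \ref{lem.sample}, and let $\xi^*$ be its string. Its wires are pure, so grid $(k,i,r)$ is tuned to the center
\[ a=\Ext(\xi^*_1\cdots\xi^*_i\,0^{L-i},\,r) . \]
By Lemma \ref{lem.center}, agent $a$ of this grid has equilibrium utility at least 1. Hence $a\in U_{k,i,r}$, for all $i$ and $r$. It follows that $\xi^*\in\Xi_{k,L}$.

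We test every string in $\bigcup_k\Xi_{k,L}$ and output one that declares a solution. This is a polynomial-time reduction from Pure-Circuit.
\end{proof}

\section{Discussion}
\label{sec.discussion}

Theorems \ref{thm.upper} and \ref{thm.lower} give a complexity-theoretic justification for using Nash bargaining in place of the HZ scheme. Up to lower-order terms in the exponent, no efficient algorithm can offer the worst-off agent a better guarantee. Large losses are also rare: by Theorem \ref{thm.upper}, the fraction of agents who lose a factor $K$ falls faster than any power of $1/K$.

Several questions remain. We do not know whether this tail bound is computationally optimal when $K$ is a constant, since the agents at the centers of our grids are a vanishing fraction of the market. Our grid agents use $\Theta(\sqrt{\log n})$ distinct utility values, and it is natural to ask for the threshold when the number of values is fixed. Finally, our results do not determine the threshold for the additive notion of \cite{CCPY}, which lies between a small constant \cite{BLXZ,OAI} and $0.0756$ \cite{LTY}.

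\end{document}
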